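\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sZ}{\mathsf{Z}}

\title{Weyl's Law with the Optimal Remainder\\ for Polyhedra and Their Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a compact surface of bounded integral curvature without cusps (for instance, a polyhedron or the boundary of an arbitrary convex body in $\R^3$). We prove that the counting function of its Laplacian obeys $N(\lambda)=\frac{A\lambda}{4\pi}+O(\sqrt\lambda)$, where $A$ is the area. The order of the remainder is optimal. For polyhedra, the constant does not depend on the number of vertices. The result extends to surfaces with boundary. In particular, the Dirichlet and Neumann counting functions of every convex plane domain of diameter $D$ differ from $\frac{A\lambda}{4\pi}$ by at most $C(D\sqrt\lambda+1)$, with an absolute constant $C$. As an application, we find the optimal uniform rate in the Euler-type limit formula for $\reg\zeta_\Delta(1)$. No parametrix is constructed for the singular metric: the proof rests on an exact sum rule and a surgery argument.
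\end{abstract}

\section{Introduction}

Let $X$ be a compact Riemann surface with a fixed smooth conformal metric $g_0$. Denote by $d$, $B(x,r)$, ${\rm d}S_0$, $K_0$ and $\Delta_0\ge0$ the distance, balls, area element, curvature and Laplacian of $g_0$. A metric $g=e^{2u}g_0$, $u\in L^1(X)$, has \emph{bounded integral curvature} if the distribution
\[
\omega=(K_0+\Delta_0u)\,{\rm d}S_0
\]
is a finite signed measure, $\omega=\omega_+-\omega_-$. A point with $\omega(\{x\})\ge2\pi$ is called a \emph{cusp}. Recall (see \cite{Res}) that
\begin{itemize}\itemsep=0pt
\item a polyhedron with conical angles $\beta_k$ at the vertices $P_k$ has $\omega=\sum_k(2\pi-\beta_k)\delta_{P_k}$;
\item every closed oriented surface of bounded curvature in the sense of Alexandrov is isometric to some $(X,g)$ of this kind;
\item the boundary of a convex body in $\R^3$ and the double of a bounded convex plane domain are such surfaces; they are spheres without cusps, with $\omega\ge0$ and $\omega(X)=4\pi$.
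\end{itemize}
For $\Lambda>0$ and $0<\delta\le1/2$, let $\mathfrak M(\Lambda,\delta)$ be the class of metrics with
\begin{equation}\label{class}
|\omega|(X)\le\Lambda,\qquad \omega_+(B(x,\delta))\le2\pi(1-\delta)\quad\text{for all }x\in X.
\end{equation}
By compactness of $X$, each metric of bounded integral curvature without cusps lies in one of these classes. For such a metric $e^{2u}\in L^p$ with some $p>1$ (Lemma~\ref{majorant}). Hence the form $q(f)=\int_X|\nabla f|^2{\rm d}S_0$ on $H^1(X)$ defines an operator $\Delta$ in $L^2(X,e^{2u}{\rm d}S_0)$ with discrete spectrum $0=\lambda_0<\lambda_1\le\cdots$. On a polyhedron, $\Delta$ is the Friedrichs Laplacian. Put $N(\lambda)=\#\{k\ge0:\lambda_k\le\lambda\}$ and let $A$ be the area of $g$.

Kokotov and Korikov \cite{KK} computed the invariant
\[
\reg\zeta_\Delta(1)=\lim_{s\to1}\Big(\sum_{k\ge1}\lambda_k^{-s}-\frac{A}{4\pi(s-1)}\Big)
\]
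for polyhedra, with a view to extremal and inverse problems. In such problems the vertices may collide, or their number may grow without bound. One then needs spectral asymptotics that are uniform over all polyhedra and survive in the limit, and a parametrix built in disjoint conical neighbourhoods of the vertices does not provide them. Our goal is to obtain such asymptotics for the counting function itself, with the same remainder as on a smooth surface.

\begin{Theorem}\label{main}
There is a constant $C=C(X,g_0,\Lambda,\delta)$ such that
\begin{equation}\label{weyl}
\Big|N(\lambda)-\frac{A\lambda}{4\pi}\Big|\le C\big(\sqrt{A\lambda}+1\big),\qquad\lambda\ge0,
\end{equation}
for every metric $g\in\mathfrak M(\Lambda,\delta)$.
\end{Theorem}

The vertices of $g$ may be dense, and $\omega$ may have a singular continuous part. The function $u$ need not be bounded on any open set.

Now let $X$ have a boundary. Let $\widehat X$ be its double, $J$ the reflection of $\widehat X$, and $g_0$ a smooth $J$-invariant conformal metric on $\widehat X$.

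\begin{Theorem}\label{mainb}
Estimate \eqref{weyl} holds for the Dirichlet and for the Neumann Laplacian of every metric on $X$ whose $J$-invariant extension to $\widehat X$ belongs to $\mathfrak M(\Lambda,\delta)$.
\end{Theorem}

In the convex case the hypotheses can be stated without reference to a conformal structure.

\begin{Theorem}\label{convex}
{\rm(i)} Estimate \eqref{weyl} holds on the boundary of every convex body in $\R^3$, with a constant depending only on an upper bound for $D^2/A$, where $D$ is the intrinsic diameter.

{\rm(ii)} There is an absolute constant $C$ such that the Dirichlet and Neumann counting functions of every convex domain $\Omega\subset\R^2$ of area $A$ and diameter $D<\infty$ obey
\[
\Big|N(\lambda)-\frac{A\lambda}{4\pi}\Big|\le C\big(D\sqrt\lambda+1\big),\qquad\lambda\ge0.
\]
\end{Theorem}

\begin{Remark}
The order $\sqrt\lambda$ cannot be improved. On the unit sphere $N$ jumps by $2l+1$ at $\lambda=l(l+1)$. Since the eigenvalues of the sphere are limits of those of convex polyhedra, there is no better uniform bound for polyhedra either. For a rectangle, the remainder is asymptotic to a nonzero multiple of the perimeter times $\sqrt\lambda$.
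\end{Remark}

In \cite{KK}, $\reg\zeta_\Delta(1)$ is viewed as an analogue of Euler's constant. The corresponding analogue of Euler's limit formula is as follows.

\begin{Corollary}\label{zeta}
In the setting of Theorem~{\rm\ref{main}} or Theorem~{\rm\ref{convex}\,(i)}, the function $\zeta_\Delta(s)-\frac{A}{4\pi(s-1)}$ extends holomorphically to $\Rea s>1/2$. For $A\lambda\ge1$ one has, with the same uniformity as in those theorems,
\[
\Big|\sum_{0<\lambda_k\le\lambda}\frac1{\lambda_k}-\frac{A}{4\pi}\log\lambda-\reg\zeta_\Delta(1)\Big|\le C\sqrt{A/\lambda}.
\]
\end{Corollary}

For smooth metrics, the estimate
\begin{equation}\label{smooth}
N(\lambda)=\frac{A\lambda}{4\pi}+O(\sqrt\lambda)
\end{equation}
goes back to Levitan, Avakumovi\'c and H\"ormander \cite{Ava,Hor} and, for a smooth boundary, to Seeley \cite{See}. See \cite[Theorem 1.2.1]{SV}, which covers both boundary conditions. We use \eqref{smooth} for the single metric $g_0$. The required smoothness was lowered in \cite{Zie,Ivr,BI} to continuous first derivatives with a suitable modulus of continuity. For one fixed polygon, \eqref{smooth} is due to Bailey and Brownell \cite{BB}; for the wave trace of one fixed polyhedron see \cite{Hil,FHH}. On Lipschitz domains, in particular on convex ones, the known bound is $O(\sqrt\lambda\log\lambda)$ \cite{NS}. Sharp asymptotics, uniform over convex domains, are available for Riesz means of positive order \cite{FL}. For general Alexandrov surfaces, the leading term follows from \cite{BS} or, when the curvature is bounded below, from \cite{AHT,ZZ}. To our knowledge, \eqref{smooth} was not known for general convex surfaces or general convex plane domains.

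The proof has three steps.

{\bf 1.} In Section~\ref{secsum} we treat a metric $e^{2v}|{\rm d}x|^2$ on a torus. We construct a symmetric matrix $y_{jk}$ with unit row sums and the following property. If the mass $y_{jk}$ is spread uniformly between $\lambda_j$ and $\lambda_k$, then the result, averaged over the quasi-momentum, is \emph{exactly} Weyl's measure. This gives the optimal remainder, with a constant depending only on $\sup|v|$ and the total curvature. The use of commutator sum rules is in the spirit of Harrell and Stubbe \cite{HS1,HS2}.

{\bf 2.} In Sections~\ref{seccut} and~\ref{secex} we show that a change of the metric inside a disc alters the remainder by essentially the number of wavelengths on the boundary of the disc. To see this, we cut the disc out and move it to the torus.

{\bf 3.} In Section~\ref{secproof} we smooth out the curvature one dyadic square at a time, from small squares to large ones. The squares are selected by their mass, as in the partitions of Birman and Solomyak \cite{BS}. At each step the metric is bounded on the scale of the current square, so the first two steps apply, and the costs form a geometric series.

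The boundary is treated in Section~\ref{secbd}. Theorem~\ref{convex} and Corollary~\ref{zeta} are derived in Section~\ref{secconv}. We make no claim about surfaces with cusps or about higher dimensions. Throughout, $\nabla^2$ is the Euclidean Laplacian $\partial_1^2+\partial_2^2$.

\section{A sum rule on the torus}\label{secsum}

Let $\T=\R^2/2\pi\Z^2$ and $W=e^{2v}$, where $v\in C^\infty(\T)$ satisfies
\begin{equation}\label{good}
|v|\le B,\qquad\int_\T|\nabla^2v|\,{\rm d}x\le B.
\end{equation}
In this section the constants depend only on $B$. Since $\int|\nabla v|^2=-\int v\nabla^2v\le B^2$, we have
\begin{equation}\label{good2}
\int_\T\big(|\nabla W^{\pm1}|^2+|\nabla^2W^{\pm1}|\big){\rm d}x\le C.
\end{equation}
For $\kappa\in[0,1]^2$ put $p=-i\nabla+\kappa$, and consider $H_\kappa=W^{-1}p^2$ in $L^2(\T,W{\rm d}x)$. Equivalently, $H_\kappa$ is the Laplacian of $W|{\rm d}x|^2$ on the quasi-periodic functions $e^{i\kappa\cdot x}\varphi(x)$. Let $\lambda_k$, $\varphi_k$ and $N_\kappa$ be its eigenvalues, orthonormal eigenfunctions and counting function. Put $A_W=\int_\T W$.

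\begin{Proposition}\label{torus}
For all $\mu\ge0$,
\[
\Big|\int_{[0,1]^2}N_\kappa(\mu)\,{\rm d}\kappa-\frac{A_W\mu}{4\pi}\Big|\le C(\sqrt\mu+1).
\]
\end{Proposition}

\subsection*{Pointwise bounds}
For $\mu\ge1$ and $x\in\T$ we have
\begin{equation}\label{point}
\sum_{\lambda_k\le\mu}|\varphi_k(x)|^2\le C\mu,\qquad\sum_{\lambda_k\le\mu}|p\varphi_k(x)|^2\le C\mu^2.
\end{equation}
Indeed, let $f$ be a unit vector in the span of these eigenfunctions. Expanding $f$ in a Fourier series, we get
\[
\|f\|_\infty\le C\Big(\sum_{n\in\Z^2}(|n+\kappa|^2+\mu)^{-2}\Big)^{1/2}\|(p^2+\mu)f\|_2\le C\mu^{1/2}.
\]
The same bound, applied to $H_\kappa f$, gives $\|p^2f\|_\infty\le C\mu^{3/2}$. By the interior gradient estimate for the Poisson equation in discs of radius $\mu^{-1/2}$,
\[
\|pf\|_\infty\le C\big(\mu^{-1/2}\|p^2f\|_\infty+\mu^{1/2}\|f\|_\infty\big)\le C\mu.
\]
Taking the supremum over $f$ yields \eqref{point}.

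\subsection*{The matrix $\boldsymbol{y_{jk}}$}
Let $\kappa\notin\Z^2$, so that all $\lambda_k>0$. Introduce the vectors in $\mathbb C^2$
\[
a_{jk}=\int(p\varphi_k)\bar\varphi_j\,{\rm d}x,\qquad
b_{jk}=\int(p\varphi_k)\bar\varphi_jW\,{\rm d}x,\qquad
c_{jk}=-i\int(\nabla W)\varphi_k\bar\varphi_j\,{\rm d}x.
\]
Integration by parts gives $a_{kj}=\bar a_{jk}$ and $\bar b_{kj}=b_{jk}+c_{jk}$. Moreover,
\[
\lambda_jb_{jk}=\int(p\varphi_k)\overline{p^2\varphi_j}=\int(p^2\varphi_k)\overline{p\varphi_j}=\lambda_k\bar b_{kj}.
\]
Therefore,
\begin{equation}\label{bc}
(\lambda_j-\lambda_k)b_{jk}=\lambda_kc_{jk},
\end{equation}
and the real numbers
\[
y_{jk}=\lambda_k^{-1}\Rea\,(a_{jk}\cdot\bar b_{jk})=\lambda_j^{-1}\Rea\,(a_{jk}\cdot b_{kj})
\]
form a symmetric matrix. For fixed $k$, the $a_{jk}$ and $b_{jk}$ are the Fourier coefficients of $W^{-1}p\varphi_k$ and $p\varphi_k$ in the basis $\{\varphi_j\}$. Parseval's identity gives the absolutely convergent sum
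\begin{equation}\label{row}
\sum_jy_{jk}=\lambda_k^{-1}\int|p\varphi_k|^2{\rm d}x=1.
\end{equation}
For a function $f$ on $[0,\infty)$, let $\langle f\rangle_{jk}$ be its mean value on the segment joining $\lambda_j$ and $\lambda_k$. If $\lambda_j=\lambda_k$, this means $f(\lambda_k)$.

\begin{Lemma}\label{sumrule}
If $f$ is a real Lipschitz function on $[0,\infty)$ with compact support and $\int_0^\infty f=0$, then
\[
\int_{[0,1]^2}\sum_{j,k}y_{jk}\langle f\rangle_{jk}\,{\rm d}\kappa=0.
\]
\end{Lemma}

\begin{proof}
The function $F(\lambda)=\lambda^{-1}\int_0^\lambda f$ is $C^1$ on $(0,\infty)$, has a bounded derivative, and vanishes for large $\lambda$. Write $F_k=F(\lambda_k)$. For $l=1,2$ put
\[
\Phi_l(\kappa)=\operatorname{Tr}\big(p_lF(H_\kappa)\big)=\sum_kF_kb^l_{kk},
\]
where the upper index denotes a component. Multiplication by $e^{ix_l}$ shows that $\Phi_l$ is $1$-periodic in $\kappa_l$.

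Fix the other coordinate of $\kappa$ to be non-integer. By Rellich's theorem \cite[Chapter VII]{Kato}, the $\lambda_k$ and $\varphi_k$ can be chosen real analytic in $\kappa_l$. Denote $\partial/\partial\kappa_l$ by a dot, and write $\dot\varphi_k=\sum_jt_{jk}\varphi_j$. Orthonormality gives $\bar t_{jk}=-t_{kj}$. Since $\dot H_\kappa=2W^{-1}p_l$, differentiating the eigenvalue equation gives
\[
\dot\lambda_k=2a^l_{kk},\qquad(\lambda_k-\lambda_j)t_{jk}=2a^l_{jk}\quad(j\ne k).
\]
Also $\dot b^l_{kk}=1+\sum_j(t_{jk}b^l_{kj}-t_{kj}b^l_{jk})$. Hence
\[
\dot\Phi_l=\sum_k\big(F_k+F'(\lambda_k)\dot\lambda_kb^l_{kk}\big)+\sum_{j,k}(F_k-F_j)t_{jk}b^l_{kj}
=\sum_kF_k+2\sum_{j,k}\langle F'\rangle_{jk}\,a^l_{jk}b^l_{kj}.
\]
In each nonzero term one of the indices belongs to a finite set, so the sums converge absolutely. The right-hand side does not depend on the choice of the eigenbasis and is bounded uniformly in $\kappa$. Add the two identities, take the real part and use \eqref{row}:
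\[
\Rea\Big(\frac{\partial\Phi_1}{\partial\kappa_1}+\frac{\partial\Phi_2}{\partial\kappa_2}\Big)
=2\sum_{j,k}y_{jk}\big(F_k+\lambda_j\langle F'\rangle_{jk}\big)=2\sum_{j,k}y_{jk}\langle f\rangle_{jk}.
\]
The last equality holds because $f=(\lambda F)'$. By periodicity, the left-hand side integrates to zero.
\end{proof}

\subsection*{Estimate of the defect}
Let $f_\mu(\lambda)=(\mu-\lambda)_+$ and $R_\kappa(\mu)=\sum_kf_\mu(\lambda_k)$. The trapezoid rule is exact for $f_\mu$ on every segment that does not contain $\mu$ in its interior. Together with \eqref{row} and the symmetry of $y_{jk}$, this gives
\begin{equation}\label{defect}
\sum_{j,k}y_{jk}\langle f_\mu\rangle_{jk}=R_\kappa(\mu)-\mathcal E_\kappa(\mu),\qquad
\mathcal E_\kappa(\mu)=\sum\nolimits^{*}y_{jk}\frac{(\mu-\lambda_k)(\lambda_j-\mu)}{\lambda_j-\lambda_k}.
\end{equation}
Here and below, $\sum^*$ runs over the pairs with $\lambda_k\le\mu<\lambda_j$.

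\begin{Lemma}\label{defectlem}
$|\mathcal E_\kappa(\mu)|\le C\mu$ for $\mu\ge1$.
\end{Lemma}

\begin{proof}
By \eqref{bc}, $|y_{jk}|\le|a_{jk}||c_{jk}|/(\lambda_j-\lambda_k)$. The fraction in \eqref{defect} does not exceed $\lambda_j-\lambda_k$. By the Cauchy--Schwarz inequality, it suffices to prove that
\begin{equation}\label{two}
\sum\nolimits^{*}(\lambda_j-\lambda_k)|a_{jk}|^2\le C\mu^2,\qquad\sum\nolimits^{*}\frac{|c_{jk}|^2}{\lambda_j-\lambda_k}\le C.
\end{equation}
Write $\varphi=\varphi_k$ and $\lambda=\lambda_k$. Since $\Rea(-i\bar\varphi\,p\varphi)=-\frac12\nabla|\varphi|^2$, every smooth real function $h$ satisfies
\begin{equation}\label{ibp}
\int h|p\varphi|^2=\lambda\int hW|\varphi|^2+\frac12\int(\nabla^2h)|\varphi|^2.
\end{equation}
For a vector field $\Psi$, the Fourier expansion gives $\sum_l\int|p\Psi_l|^2=\int\big(|p\cdot\Psi|^2+|p\times\Psi|^2\big)$.

First take $\Psi=hp\varphi$ with $h=W^{-1}$. Then $p\cdot\Psi=\lambda\varphi-i\nabla h\cdot p\varphi$ and $p\times\Psi=-i\nabla h\times p\varphi$, whence
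\[
\sum_j\lambda_j|a_{jk}|^2=\lambda^2\int|\varphi|^2+\lambda\int(\nabla^2h)|\varphi|^2+\int|\nabla h|^2|p\varphi|^2.
\]
Subtracting $\lambda\sum_j|a_{jk}|^2=\lambda\int h|p\varphi|^2$ and using \eqref{ibp}, we obtain
\[
\sum_j(\lambda_j-\lambda_k)|a_{jk}|^2=\frac{\lambda_k}2\int(\nabla^2W^{-1})|\varphi_k|^2+\int|\nabla W^{-1}|^2|p\varphi_k|^2.
\]
Sum this over $\lambda_k\le\mu$. The terms with $\lambda_j\le\mu$ cancel in pairs, and \eqref{good2}, \eqref{point} give the first estimate in \eqref{two}.

Next take $\Psi=p\varphi$. In the same way,
\[
\sum_j(\lambda_j-\lambda_k)|b_{jk}|^2=\lambda_k^2\int W^2|\varphi_k|^2-\lambda_k\int W|p\varphi_k|^2=-\frac{\lambda_k}2\int(\nabla^2W)|\varphi_k|^2.
\]
Sum over $\lambda_k\le\mu$; the right-hand side becomes $O(\mu^2)$. By \eqref{bc} and $|c_{jk}|=|c_{kj}|$, two terms $(j,k)$ and $(k,j)$ with distinct $\lambda_j,\lambda_k\le\mu$ together contribute $-(\lambda_j+\lambda_k)|c_{jk}|^2$. Furthermore,
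\begin{equation}\label{cHS}
\sum_{\lambda_k\le\mu}\sum_j|c_{jk}|^2=\sum_{\lambda_k\le\mu}\int W^{-1}|\nabla W|^2|\varphi_k|^2\le C\mu.
\end{equation}
It follows that $\sum^*\lambda_k^2|c_{jk}|^2/(\lambda_j-\lambda_k)\le C\mu^2$. This bounds the part of the second sum in \eqref{two} where $\lambda_k\ge\mu/2$. In the remaining part $\lambda_j-\lambda_k>\mu/2$, and \eqref{cHS} applies directly.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{torus}]
Apply Lemma~\ref{sumrule} to $f=\mu^{-2}f_\mu-\mu_1^{-2}f_{\mu_1}$. In view of \eqref{defect}, the quantity
\[
\mu^{-2}\int\big(R_\kappa(\mu)-\mathcal E_\kappa(\mu)\big)\,{\rm d}\kappa
\]
does not depend on $\mu$. Let $\mu\to\infty$. By Lemma~\ref{defectlem} and the classical Weyl law, which is uniform in $\kappa$ by Dirichlet--Neumann bracketing, this quantity equals $A_W/8\pi$. Thus
\[
\int R_\kappa(\mu)\,{\rm d}\kappa=\frac{A_W\mu^2}{8\pi}+O(\mu),\qquad\mu\ge1.
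\]
For $\mu\ge4$ it remains to use the inequalities
\[
R_\kappa(\mu)-R_\kappa(\mu-\sqrt\mu)\le\sqrt\mu\,N_\kappa(\mu)\le R_\kappa(\mu+\sqrt\mu)-R_\kappa(\mu).
\]
For $\mu<4$ the claim follows from the monotonicity of $N_\kappa$.
\end{proof}

\section{Cutting along a closed curve}\label{seccut}

Let $H$ be the Laplacian of a smooth metric on a compact surface. Dirichlet or Neumann conditions on the boundary and quasi-periodicity conditions are allowed. We write $N$ for its counting function, $q$ for its form and $\|\cdot\|$ for the $L^2$-norm. Suppose that the interior of the surface contains a collar $\{|s|\le w\}\times\R/2\pi\Z$ with the metric $V({\rm d}s^2+{\rm d}t^2)$. The functions may be quasi-periodic in $t$. Let $N^{\rm cut}$ be the counting function with an additional Dirichlet condition on the curve $s=0$. By the min-max principle, $N^{\rm cut}\le N$. Our aim here is a converse inequality.

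Let $\lambda>0$ and $M\ge1$ satisfy
\begin{equation}\label{Mcond}
Mw\ge4,\qquad\lambda\sup V\le M^2/4.
\end{equation}
Fix, once and for all, an even smooth function $Q_0\colon\R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $(-2,2)$. Put
\[
Q=Q_0(-i\partial_t/M),\qquad\eta=e^{-Mw/4},\qquad\chi(s)=e^{-M|s|/4}-\eta.
\]
The operator $1-Q$ is the convolution in $t\in\R$ with a kernel $K$, and $\int|K(\tau)|(1+M|\tau|)^2{\rm d}\tau\le C$. Let $\mathcal V$ be the span of the eigenfunctions with eigenvalues at most $\lambda$. Define operators $\sG$ and $\sZ$ on $\mathcal V$ by
\[
\sG\varphi=\nabla(\chi Q\varphi),\qquad\sZ\varphi=Q(V\varphi)-VQ\varphi.
\]
Their values are measured in the norm $\|\cdot\|_0$ of $L^2({\rm d}s\,{\rm d}t)$ on the collar.

\begin{Lemma}\label{cut}
There are absolute constants $C,c>0$ with the following properties.

{\rm(i)} Both in the operator norm and in the Hilbert--Schmidt norm,
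\[
\|\sG\|\le C\big(\lambda M^{-1}\|\sZ\|+\eta\sqrt\lambda\,\|{\rm Id}_{\mathcal V}\|\big).
\]

{\rm(ii)} If $0<\epsilon\le1$ and $\|\sG\varphi\|_0^2\le c\epsilon\lambda\|\varphi\|^2$ on a subspace of $\mathcal V$ of codimension $n$, then
\[
N(\lambda)\le N^{\rm cut}\big((1+\epsilon)\lambda\big)+n+4M+1.
\]
\end{Lemma}

\begin{proof}
(i) Let $\varphi\in\mathcal V$ and $f=Q\varphi$. All frequencies of $f$ in $t$ have modulus at least $M$, so
\begin{equation}\label{high}
M\|\chi f\|_0\le\|\sG\varphi\|_0,\qquad M\|f\|_0\le\|\partial_t\varphi\|_0\le\sqrt\lambda\,\|\varphi\|.
\end{equation}
Since $\chi$ is Lipschitz and vanishes at $s=\pm w$,
\[
\|\sG\varphi\|_0^2=-\Rea\int\chi^2\bar f\,\nabla^2f+\int|\chi'|^2|f|^2.
\]
Here $-\nabla^2f=Q(VH\varphi)=VQH\varphi+\sZ H\varphi$ and $|\chi'|^2\le\frac18M^2(\chi^2+\eta^2)$. Using \eqref{Mcond}, and \eqref{high} for both $\varphi$ and $H\varphi$, we get
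\[
\frac78\|\sG\varphi\|_0^2\le\|\sG\varphi\|_0\Big(\frac{\|\sG H\varphi\|_0}{4\lambda}+\frac{\|\sZ H\varphi\|_0}{M}\Big)+\frac{\eta^2\lambda}8\|\varphi\|^2.
\]
Take the supremum over unit vectors, or sum over an orthonormal basis of $\mathcal V$. Since $H$ has norm at most $\lambda$ on $\mathcal V$, in both cases
\[
\frac58\|\sG\|^2\le\frac\lambda M\|\sG\|\|\sZ\|+\frac{\eta^2\lambda}8\|{\rm Id}_{\mathcal V}\|^2,
\]
which implies (i).

(ii) In the given subspace, consider the functions $\varphi$ whose restriction to $s=0$ has no frequencies in $(-2M,2M)$. This imposes at most $4M+1$ linear conditions. For such $\varphi$, put $e=(1-\eta)^{-1}\chi Q\varphi$, extended by zero. Then $\varphi-e$ vanishes on $s=0$. By \eqref{Mcond} and \eqref{high},
\[
q(e)+\lambda\|e\|^2\le C\|\sG\varphi\|_0^2.
\]
Let $\lambda'=(1+\epsilon)\lambda$ and $\mathfrak a(f)=\lambda'\|f\|^2-q(f)$. On $\mathcal V$ we have $\epsilon\lambda\le\lambda'-H\le\lambda'$. Therefore $\mathfrak a(\varphi)\ge\epsilon\lambda\|\varphi\|^2$ and
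\[
|\mathfrak a(\varphi,e)|=|((\lambda'-H)\varphi,e)|\le\mathfrak a(\varphi)^{1/2}\sqrt{\lambda'}\,\|e\|.
\]
Consequently,
\[
\mathfrak a(\varphi-e)\ge\tfrac12\mathfrak a(\varphi)-2\lambda'\|e\|^2-q(e)\ge\big(\tfrac12-Cc\big)\epsilon\lambda\|\varphi\|^2.
\]
For small $c$ this is positive whenever $\varphi\ne0$. Thus the map $\varphi\mapsto\varphi-e$ is injective, and the min-max principle gives (ii).
\end{proof}

\begin{Remark}\label{cutrem}
The same proof applies to two disjoint collars at once, with $4M+1$ replaced by $8M+2$. It also applies to the even or to the odd functions under an isometric reflection that acts on the collar by $t\mapsto-t$, because $\chi Q$ preserves parity.
\end{Remark}

\section{Changing the metric in a disc}\label{secex}

Denote by $N(\lambda,v)$ and $A(v)$ the counting function and the area of the metric $e^{2v}g_0$ on $X$. Put
\[
E(\lambda,v)=N(\lambda,v)-\frac{A(v)\lambda}{4\pi}.
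\]
From now on $\lambda$ is large and
\[
\epsilon=\lambda^{-2/3}.
\]

\begin{Proposition}\label{exchange}
Let $B\ge1$, and let $v_1,v_2\in C^\infty(X)$ satisfy $A(v_i)\le B$. Let $x$ be a conformal coordinate mapping a domain in $X$ onto $\{|x|<2\}$. Suppose that $v_1=v_2$ outside $\{|x|<1/2\}$, and that $e^{2v_i}g_0=m\,e^{2\tilde v_i}|{\rm d}x|^2$ in $\{|x|<2\}$, where $m>0$ is a constant and
\begin{equation}\label{hyp}
|\tilde v_i|\le B,\qquad\int|\nabla^2\tilde v_i|\,{\rm d}x\le B,\qquad|\nabla^2\tilde v_i|\le\lambda^B.
\end{equation}
Then, for $\lambda\ge C(B)$ and $\lambda/2\le\lambda'\le2\lambda$,
\begin{equation}\label{step}
E(\lambda',v_1)\le E\big((1+\epsilon)\lambda',v_2\big)+C(B)\big(\sqrt{m\lambda}+\lambda^{2/5}\big).
\end{equation}
\end{Proposition}

\begin{proof}
Note that $m\le C$, since $A(v_1)\le B$. Put
\[
M=C_0\sqrt{m\lambda}+\lambda^{2/5},\qquad w=M^{-9/10},
\]
where $C_0=C_0(B)$ is large. Then $C^{-1}\lambda^{-9/20}\le w\le\lambda^{-9/25}$ and $Mw\ge\lambda^{1/25}$.

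{\bf 1.} \emph{Choice of a circle.} Let $\sigma=|\nabla^2\tilde v_1|\,{\rm d}x$. Apply the weak-type maximal inequality to the image of $\sigma$ under $x\mapsto|x|$. It gives a radius $\rho\in[1,5/4]$ such that
\[
\sigma\big\{\,\big||x|-\rho\big|\le\tau\big\}\le C\tau\qquad\text{for all }\tau>0.
\]
Consider the collar $x=\rho e^{s+it}$, $|s|\le w$. We claim that any two of its points with $|x-x'|\le3w$ satisfy
\begin{equation}\label{osc}
|\tilde v_1(x)-\tilde v_1(x')|\le Cw\log\lambda.
\end{equation}
Indeed, $\tilde v_1$ is the sum of the logarithmic potential of $\nabla^2\tilde v_1$ and a harmonic function. The latter is bounded in $L^1$, so its gradient is bounded for $|x|\le3/2$. The disc of radius $\tau\ge w$ about $x$ has $\sigma$-mass at most $C\tau$. Hence the region $|y-x|>6w$ contributes at most
\[
Cw\int_{|y-x|>6w}|y-x|^{-1}\sigma({\rm d}y)\le Cw\log\lambda
\]
to the difference of the potentials. The region $|y-x|\le6w$ has mass at most $Cw$. It contributes at most $Cw\log\lambda$ to each of the two potentials; at distances below $\lambda^{-B-1}$ we use the last bound in \eqref{hyp}. This proves \eqref{osc}.

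{\bf 2.} \emph{Cost of the cut.} On the collar the two metrics coincide and equal $V({\rm d}s^2+{\rm d}t^2)$, where $C^{-1}m\le V\le Cm$. Thus \eqref{Mcond} holds for $\lambda'$. By \eqref{osc},
\[
|V(s,t+\tau)-V(s,t)|\le Cm(w+|\tau|)\log\lambda.
\]
The bound on the kernel $K$ then gives $\|\sZ\|\le C\sqrt m\,w\log\lambda$ in the operator norm. By Lemma~\ref{cut}\,(i),
\[
\|\sG\|^2\le C\lambda\big(w^2\log^2\lambda+\eta^2\big)\le C\lambda\cdot\lambda^{-18/25}\log^2\lambda\le c\epsilon\lambda'.
\]
Hence Lemma~\ref{cut}\,(ii) gives
\begin{equation}\label{cutcost}
N(\lambda')\le N^{\rm cut}\big((1+\epsilon)\lambda'\big)+4M+1
\end{equation}
on \emph{every} surface containing this collar.

{\bf 3.} \emph{Exchange of the discs.} Let $\xi$ be a radial cut-off function equal to $1$ for $|x|\le3/2$ and supported in $|x|<7/4$. Regard $\{|x|<2\}$ as a subset of $\T$, and equip $\T$ with the metrics $m\,e^{2\xi\tilde v_i}|{\rm d}x|^2$. Denote their counting functions by $N_\kappa^{(i)}$ and their areas by $A^{(i)}$. Caccioppoli's inequality and \eqref{hyp} give $\int_{|x|<7/4}|\nabla\tilde v_i|^2\le C$. So the functions $\xi\tilde v_i$ satisfy \eqref{good} with a constant depending only on $B$.

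Cut the first metric on $X$ and the second metric on $\T$ along $|x|=\rho$. We get the same four Dirichlet problems as by cutting the second metric on $X$ and the first metric on $\T$, since the Dirichlet problems in the discs do not depend on $\kappa$. With $\lambda''=(1+\epsilon)\lambda'$, inequality \eqref{cutcost} and the bound $N^{\rm cut}\le N$ therefore give
\[
N(\lambda',v_1)+N_\kappa^{(2)}(\lambda')\le N(\lambda'',v_2)+N^{(1)}_\kappa(\lambda'')+8M+2.
\]
Integrate over $\kappa$, and apply Proposition~\ref{torus} with $\mu=m\lambda'$ and $\mu=m\lambda''$. Since $A(v_1)+A^{(2)}=A(v_2)+A^{(1)}$, the area terms cancel up to $O(\epsilon\lambda)=O(\lambda^{1/3})$. This yields \eqref{step}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{secproof}

In this section the constants depend only on $X,g_0,\Lambda,\delta$. Estimate \eqref{weyl} is invariant under rescaling of $g$, so we assume that $\int u\,{\rm d}S_0=0$.

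\subsection*{Partial smoothings of the metric}
Choose finitely many holomorphic coordinates $z_\alpha\colon U_\alpha\to\{|z|<100\}$, each extending to a neighbourhood of $\overline{U_\alpha}$, such that the preimages of the square $S=[-\frac12,\frac12)^2$ cover $X$. Partitioning $X$ accordingly, write
\[
\Delta_0u\,{\rm d}S_0=\sum_\alpha\nu_\alpha,
\]
where $\nu_\alpha$ is a measure on $S$ in the coordinate $z_\alpha$ and $\sum_\alpha|\nu_\alpha|(S)\le C$. The positive parts of the $\nu_\alpha$ are dominated by $\omega_++C\,{\rm d}S_0$.

Let $\psi$ be a smooth radial probability density supported in the unit disc. Put
\[
\psi_r=r^{-2}\psi(\cdot/r),\qquad\ell(z)=\frac1{2\pi}\log\frac1{|z|},\qquad\ell_r=\ell*\psi_r.
\]
Since $\ell$ is superharmonic, $\ell\ge\ell_r\ge\ell_1$ for $r\le1$. Also $\ell_r=\ell$ for $|z|\ge r$. Given a family $\varrho=(\varrho_\alpha)$ of Borel functions $S\to(0,1]$ with finitely many values, define
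\[
u[\varrho]=u-\sum_\alpha\int_S\big(\ell-\ell_{\varrho_\alpha(y)}\big)(z_\alpha-y)\,\nu_\alpha({\rm d}y),
\]
where each summand is extended by zero. Then $u[\varrho]$ is smooth, and
\begin{equation}\label{lapl}
\Delta_0u[\varrho]\,{\rm d}S_0=\sum_\alpha\Big(\int_S\psi_{\varrho_\alpha(y)}(z_\alpha-y)\,\nu_\alpha({\rm d}y)\Big){\rm d}^2z_\alpha.
\end{equation}
Thus the mass at $y$ is spread over a disc of radius $\varrho_\alpha(y)$. The mean value of $u[\varrho]$ is bounded, so $A(u[\varrho])\ge C^{-1}$ by Jensen's inequality; the same holds for $A(u)$. The function $u_*=u[1]$ satisfies $|u_*|+|\nabla u_*|+|\Delta_0u_*|\le C$.

\begin{Lemma}\label{majorant}
There is a function $U$ such that $u\le U$, $u[\varrho]\le U$ for all $\varrho$, and $\|e^{2U}\|_{L^p}\le C$, where $p=1+\delta$.
\end{Lemma}

\begin{proof}
We have $0\le\ell_r-\ell_1\le\ell-\ell_1\le\ell_++C$. Comparing $u$ and $u[\varrho]$ with $u_*$, we see that one can take
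\[
U(x)=C+\frac1{2\pi}\int_X\log_+\frac1{d(x,y)}\,\omega_+({\rm d}y).
\]
To bound $e^{2U}$ we argue as in \cite{BM}. For $x\in B(x_0,\delta/2)$, the mass outside $B(x_0,\delta)$ gives a bounded contribution to $U$. The mass $\theta$ inside is at most $2\pi(1-\delta)$. If $\theta>0$, Jensen's inequality gives
\[
e^{2pU(x)}\le\frac C\theta\int_{B(x_0,\delta)}\big(1+d(x,y)^{-p\theta/\pi}\big)\,\omega_+({\rm d}y).
\]
This has a bounded integral in $x$, because $p\theta/\pi\le2(1-\delta^2)$.
\end{proof}

In particular, all the areas lie between two positive constants. Since $N$ is monotone, it suffices to prove that $|E(\lambda,u)|\le C\sqrt\lambda$ for large $\lambda$. Fix such a $\lambda$.

\subsection*{The initial smoothing}
Let $p_1=1+\delta/2$, and define $n$ by $1/p_1=1/p+1/n$. Let $h$ be the largest integer power of $2$ not exceeding $\lambda^{-2n}$, and put $v_0=u[h]$. Since $\|\ell-\ell_h\|_{L^n}=Ch^{2/n}$, Lemma~\ref{majorant} and the inequalities of Minkowski and H\"older give
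\[
\|e^{2u}-e^{2v_0}\|_{L^{p_1}}\le C\|e^{2U}\|_{L^p}\|u-v_0\|_{L^n}\le C\lambda^{-4}.
\]
Let $\|\cdot\|$ be the $L^2$-norm of either of the two metrics. Both densities are bounded in $L^p$, and both areas are bounded below. Hence the Sobolev and Poincar\'e inequalities give $\|f\|_{H^1}^2\le C(q(f)+\|f\|^2)$ and
\[
\int|f|^2\,|e^{2u}-e^{2v_0}|\,{\rm d}S_0\le C\lambda^{-4}\big(q(f)+\|f\|^2\big).
\]
So the two squared norms agree up to a factor $1+O(\lambda^{-3})$ on all functions with $q(f)\le2\lambda\|f\|^2$. By the min-max principle,
\begin{equation}\label{init}
E(\lambda',u)\le E\big((1+\epsilon)\lambda',v_0\big)+C\lambda^{1/3},\qquad\lambda/2\le\lambda'\le2\lambda,
\end{equation}
and the same holds with $u$ and $v_0$ interchanged.

\subsection*{Heavy squares}
Put $\beta=\min\{\delta/4,\,1/(40n)\}$. A dyadic subsquare $P$ of $S$ in the chart $\alpha$, of side $r>h$, is called \emph{heavy} if $|\nu_\alpha|(P)>r^\beta$ or $P=S$. There are at most $Cr^{-\beta}$ heavy squares of side $r$. List the heavy squares of all the charts as $P_1,\dots,P_I$, with non-decreasing sides $r_1\le\dots\le r_I$. Then
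\begin{equation}\label{count}
I\le Ch^{-\beta}\le C\lambda^{1/20}.
\end{equation}
Put $\varrho^0\equiv h$. Obtain $\varrho^i$ from $\varrho^{i-1}$ by assigning the value $r_i$ on $P_i$, in the corresponding chart. Let $v_i=u[\varrho^i]$. Then $v_I=u_*$, and $v_i-v_{i-1}$ is supported in the disc of radius $2r_i$ about the centre of $P_i$.

\begin{Lemma}\label{growth}
Let $v$ be $v_{i-1}$ or $v_i$, and let $r=r_i$. Then, for all $x\in X$,
\begin{equation}\label{gr}
\int_{B(x,t)}|\Delta_0v|\,{\rm d}S_0\le C(t/r)^\beta,\qquad0<t\le r.
\end{equation}
For each $L\ge1$, the oscillation of $v$ on any ball of radius $Lr$ is at most $C(L)$.
\end{Lemma}

\begin{proof}
Let $v=u[\varrho]$. The values of $\varrho$ are dyadic numbers in $[h,r]$, and all heavy squares of side less than $r$ have already been processed. Hence
\begin{equation}\label{light}
\text{a dyadic square of side $s$ with $\varrho_\alpha(y)<s<r$ that contains $y$ has $|\nu_\alpha|$-mass at most $s^\beta$.}
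\end{equation}
The total mass in \eqref{lapl} is bounded, so we may assume that $t\le r/4$.

The points $y$ with $\varrho_\alpha(y)<t$ that contribute to $B(x,t)$ lie in a bounded number of dyadic squares of side $s\in[t,2t)$. By \eqref{light}, they contribute at most $Ct^\beta$.

Now let $s\ge t$ be dyadic. The contributing points with $\varrho_\alpha(y)=s$ lie within distance $Cs$ of $x$, and each puts a fraction at most $C(t/s)^2$ of its mass into $B(x,t)$. If $2s<r$, their total mass is at most $Cs^\beta$, by \eqref{light} for the squares of side $2s$. If $s\ge r/2$, their total mass is at most $C$. Summing over $s$, we bound the integral in \eqref{gr} by $Ct^\beta+C(t/r)^2\le C(t/r)^\beta$.

The Green function of $g_0$ is $G(x,y)=-\frac1{2\pi}\log d(x,y)+O(1)$. For $d(x,x')\le2Lr$ this gives
\[
|G(x,y)-G(x',y)|\le C(L)+\log_+\frac r{d(x,y)}+\log_+\frac r{d(x',y)}.
\]
By \eqref{gr}, the right-hand side has a bounded integral against $|\Delta_0v|\,{\rm d}S_0$. This proves the second assertion.
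\end{proof}

\subsection*{Summation of the costs}
Let $P_i$ lie in the chart $\alpha$ and have centre $\zeta_i$. Take $x=(z_\alpha-\zeta_i)/(4r_i)$, and let $m_i$ be the value at $x=0$ of the density of $e^{2v_i}g_0$ in this coordinate. The pair $v_{i-1},v_i$ satisfies the hypotheses of Proposition~\ref{exchange}, in either order, with $B\le C$. Indeed:
\begin{itemize}\itemsep=0pt
\item the first bound in \eqref{hyp} follows from Lemma~\ref{growth} and the equality $v_{i-1}=v_i$ for $|x|\ge1/2$;
\item the second bound follows from \eqref{lapl};
\item the third bound follows from $|\Delta_0v_i|\le Ch^{-2}\le C\lambda^{4n}$.
\end{itemize}
Moreover, by Lemma~\ref{majorant} and H\"older's inequality,
\[
m_i\le C\int_{|x|<2}e^{2U}{\rm d}S_0\le Cr_i^{2\delta/(1+\delta)}\le Cr_i^\delta.
\]
Since $\beta\le\delta/4$, we conclude that
\begin{equation}\label{geom}
\sum_{i\le I}\sqrt{m_i}\le C\sum_{r=1,\frac12,\frac14,\dots}r^{-\beta}r^{\delta/2}\le C.
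\end{equation}

It remains to pass from $v_I=u_*$ to $0$. Take a smooth partition of unity $\{\chi_\alpha\}$ with $\chi_\alpha$ supported in $\{|z_\alpha|<2\}$, and subtract the functions $\chi_\alpha u_*$ one at a time. This is a bounded number of further steps. Each satisfies the hypotheses of Proposition~\ref{exchange} with $x=z_\alpha/4$ and $m=1$. We have obtained a chain $v_0,\dots,v_{I'}=0$ with $I'\le C\lambda^{1/20}$.

Put $\gamma=(1+\epsilon)^{I'+1}$; for large $\lambda$ we have $\gamma\le2$. Apply \eqref{init}, and then \eqref{step} along the chain. By \eqref{geom},
\[
E(\lambda,u)\le E(\gamma\lambda,0)+C\sqrt\lambda+C\lambda^{1/20}\lambda^{2/5}.
\]
Running through the chain in the opposite direction, we get
\[
E(\lambda/\gamma,0)\le E(\lambda,u)+C\sqrt\lambda+C\lambda^{1/20}\lambda^{2/5}.
\]
By \eqref{smooth} for $g_0$, both $E(\gamma\lambda,0)$ and $E(\lambda/\gamma,0)$ are $O(\sqrt\lambda)$. Theorem~\ref{main} is proved.\qed

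\section{Surfaces with boundary}\label{secbd}

The Dirichlet and Neumann problems on $X$ are the restrictions of the problem on $\widehat X$ to $J$-odd and $J$-even functions. We first prove the corresponding version of Proposition~\ref{torus}. Let $v$ satisfy \eqref{good} and be even in $x_2$. Denote by $N^+_{\kappa_1}$ and $N^-_{\kappa_1}$ the counting functions of $H_{(\kappa_1,0)}$ on functions that are even and odd in $x_2$.

\begin{Lemma}\label{half}
For all $\mu\ge0$,
\[
\Big|\int_0^1N^\pm_{\kappa_1}(\mu)\,{\rm d}\kappa_1-\frac{A_W\mu}{8\pi}\Big|\le C(B)(\sqrt\mu+1).
\]
\end{Lemma}

\begin{proof}
It suffices to consider large $\mu$. Cut $\T$ along the circles $x_2=0$ and $x_2=\pi$. For every $\kappa_2$, the resulting Dirichlet problem has the counting function $2N^-_{\kappa_1}$. Apply Lemma~\ref{cut} and Remark~\ref{cutrem} with $\lambda=\mu$, $V=W$, $w=1$ and $M=C_0\sqrt\mu$.

By the Cauchy--Schwarz inequality, \eqref{point} and \eqref{good2},
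\[
\|\sZ\|_{\rm HS}^2\le C\mu\int|K(\tau)|\int_\T|W(x_1+\tau,x_2)-W(x)|^2\,{\rm d}x\,{\rm d}\tau\le\frac{C\mu}{M^2}\int_\T|\nabla W|^2\le C.
\]
Also $\dim\mathcal V\le C\mu$ and $\eta=e^{-M/4}$. Hence $\|\sG\|^2_{\rm HS}\le C\mu$. So at most $C\sqrt\mu$ eigenvalues of $\sG^*\sG$ exceed $c\sqrt\mu$. Lemma~\ref{cut}\,(ii) with $\epsilon=\mu^{-1/2}$ now gives
\[
2N^-_{\kappa_1}(\mu)\le N_\kappa(\mu)\le2N^-_{\kappa_1}(\mu+\sqrt\mu)+C\sqrt\mu.
\]
Integrating over $\kappa$ and using Proposition~\ref{torus}, we get the claim for $N^-$. The claim for $N^+$ follows from the same inequalities with $\kappa_2=0$, because $N_{(\kappa_1,0)}=N^+_{\kappa_1}+N^-_{\kappa_1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainb}]
Fix one of the two boundary conditions, and let $E$ denote the corresponding remainder on $X$. Inequality \eqref{step} remains true in the following two situations.

(a) The disc $\{|x|<2\}$ does not meet $\partial X$. Here the proof is unchanged.

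(b) The disc lies in $\widehat X$ and meets $\partial X$ exactly along its real diameter. The reflection $J$ acts on it by $x\mapsto\bar x$, and $v_1,v_2$ are $J$-invariant. Here we restrict all the operators in the proof to functions of the given parity and take $\kappa_2=0$. Inequality \eqref{cutcost} holds by Remark~\ref{cutrem}, and Lemma~\ref{half} replaces Proposition~\ref{torus}.

Choose the charts on $\widehat X$ so that each of them either avoids $\partial X$, or meets it exactly along the real diameter and turns $J$ into complex conjugation. Construct the chain $v_0,\dots,v_{I'}$ on $\widehat X$ as in Section~\ref{secproof}, and replace each $v_i$ by $(v_i+v_i\circ J)/2$. The functions $u$ and $U$ are $J$-invariant, and Lemma~\ref{growth} holds at all points of $\widehat X$. Hence all the bounds of Section~\ref{secproof} are preserved, including \eqref{init} for each parity.

Each step now changes the metric in $D\cup JD$, where $D$ is a coordinate disc of radius $2r$ and $r\le1$. If the concentric disc of radius $8r$ avoids $\partial X$, we are in situation (a), for that one of the discs $D$, $JD$ which lies in $X$. Otherwise $D\cup JD$ lies in a disc of radius $10r$ centred on the real axis. We are then in situation (b), with the concentric disc of radius $40r$ as $\{|x|<2\}$. In both cases \eqref{hyp} holds and $m\le Cr^\delta$, as before. The summation of the costs is unchanged, and the proof ends with \eqref{smooth} for $g_0$ on $X$.
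\end{proof}

\section{Convex surfaces, convex domains and $\boldsymbol{\reg\zeta_\Delta(1)}$}\label{secconv}

Let $g_0$ be the metric of the unit sphere $S^2\subset\R^3$. We need three classical facts.
\begin{itemize}\itemsep=0pt
\item Let $\omega$ be a positive measure on $S^2$ in which each atom has less than half of the total mass. Then $\omega$ has a unique conformal barycentre in the hyperbolic ball, and moving it to the origin gives $\int x\,\omega({\rm d}x)=0$ \cite{DE,MZ}.
\item On a closed surface of non-negative curvature with area $A$ and diameter $D$, each ball of radius $R\le D$ has area at least $A(R/D)^2$ \cite[Section~10.6]{BBI}.
\item The first nonzero Neumann eigenvalue of a convex domain of diameter $D$ is at least $\pi^2/D^2$ \cite{PW}.
\end{itemize}

\begin{Lemma}\label{normal}
A convex surface, or the double of a convex plane domain, with $D^2\le LA$ is isometric to a metric of class $\mathfrak M(4\pi,\delta)$ on $S^2$, where $\delta=\delta(L)$. For a double, one may take $J$ to be the reflection in the equator.
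\end{Lemma}

\begin{proof}
Move the barycentre of $\omega$ to the origin. In the case of a double, start from a Riemann map, so that $J$ is the reflection in the equator. The barycentre is then fixed by $J$, and it can be moved by a M\"obius map commuting with $J$.

Let $\delta$ be small, and suppose that $\omega(B(P,\delta))>2\pi(1-\delta)$. The constants below are absolute. Since $\int(1+x\cdot P)\,\omega({\rm d}x)=4\pi$, the ball $B(P,\delta)$ has mass $2\pi+O(\delta)$, and the integral over its complement is $O(\delta)$. Take the stereographic coordinate $z$ with $z(P)=0$. Then the annulus $\mathcal A=\{\delta^{1/4}\le|z|\le\delta^{-1/4}\}$ has mass $O(\delta^{1/2})$, and the disc inside it has mass $2\pi+O(\delta^{1/2})$.

Write the metric as $e^{2\phi}|{\rm d}z/z|^2$. Up to an additive constant $\phi_0$,
\[
\phi(z)=\log|z|-\frac1{2\pi}\int_{|y|\le\delta^{-1/4}}\log|z-y|\,\omega({\rm d}y)-\frac1{2\pi}\int_{|y|>\delta^{-1/4}}\log\Big|1-\frac zy\Big|\,\omega({\rm d}y).
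\]
Put $T=\frac18\log(1/\delta)$. On the cylinder $\big|\log|z|\big|\le T$ we obtain
\[
\phi=\phi_0+O(1)+U,\qquad U(z)=\frac1{2\pi}\int_{\mathcal A}\log_+\frac1{|1-y/z|}\,\omega({\rm d}y)\ge0.
\]
By Jensen's inequality, as in Lemma~\ref{majorant}, the cylinder has area at most $Ce^{2\phi_0}T$. Since $U\ge0$, it contains a ball of radius $R=C^{-1}e^{\phi_0}T\le D$ centred on $|z|=1$. This ball has area at least $R^2/L$, and therefore $T\le CL$. So \eqref{class} holds as soon as $\delta<e^{-C'L}$, with a suitable absolute constant $C'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{convex}]
Part (i) follows from Lemma~\ref{normal} and Theorem~\ref{main}. By Lemma~\ref{normal} and Theorem~\ref{mainb}, part (ii) holds for convex domains with $D^2/A$ bounded, with a constant depending on the bound.

In the general case of (ii), let $[0,D]\times\{0\}$ be a diameter of $\Omega$, and let $\lambda>0$. For an interval $I\subset[0,D]$, let $\Omega_I$ be the part of $\Omega$ over $I$, and let $H_I$ be the supremum of the lengths of its vertical chords. Bisect $[0,D]$ repeatedly, stopping at an interval $I$ as soon as $|I|\le\max\{H_I,\lambda^{-1/2}\}$. Each final interval has $H_I\le2|I|$, so $\Omega_I$ has diameter at most $5|I|$. Unless $I=[0,D]$, we also have $|I|>\lambda^{-1/2}/2$.

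If $H_I\ge|I|$, then $|\Omega_I|\ge|I|^2/2$ by convexity, and the case already proved applies to $\Omega_I$. Otherwise $|I|\le\lambda^{-1/2}$. A square grid then cuts $\Omega_I$ into a bounded number of convex pieces of diameter less than $\pi\lambda^{-1/2}$. Each piece has only one Neumann eigenvalue not exceeding $\lambda$, so both counting functions of $\Omega_I$ are $O(1)$.

In both cases, the Dirichlet and Neumann counting functions of $\Omega_I$ equal
\[
\frac{|\Omega_I|\lambda}{4\pi}+O\big(|I|\sqrt\lambda+1\big).
\]
There are at most $2D\sqrt\lambda+1$ intervals, and their lengths add up to $D$. Dirichlet--Neumann bracketing completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{zeta}]
Put $E(t)=N(t)-At/4\pi$. For $\Rea s>1$, integration by parts gives
\[
\zeta_\Delta(s)=\sum_{0<\lambda_k\le\lambda}\lambda_k^{-s}+\frac{A\lambda^{1-s}}{4\pi(s-1)}-\frac{E(\lambda)}{\lambda^s}+s\int_\lambda^\infty\frac{E(t)}{t^{s+1}}\,{\rm d}t.
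\]
By \eqref{weyl}, the integral is holomorphic for $\Rea s>1/2$. Subtract the pole and let $s\to1$. The second term becomes $-\frac A{4\pi}\log\lambda$, and the last two terms are $O(\sqrt{A/\lambda})$.
\end{proof}

\end{document}
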